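\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inp}[2]{\langle #1, #2 \rangle}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
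\newtheorem{defi}[thrm]{Definition}
\newtheorem{rem}[thrm]{Remark}

\title[A confining gauge theory in the continuum]{The continuum limit of a confining non-abelian gauge theory in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the continuum and thermodynamic limit of an interacting Hamiltonian lattice gauge theory in two space dimensions, for every compact connected semisimple structure group. The Hamiltonian has the electric term of Kogut and Susskind and the magnetic term $|D_AB|^2$ of Ho\v{r}ava's non-relativistic Yang--Mills theory. The time evolutions converge when both cutoffs are removed, at arbitrary relative rates, and the limit is invariant under all Euclidean motions of space. The limit theory confines: on a cylinder of circumference $L$, the energy of a non-trivial electric flux lies between two positive multiples of $L$. On the plane it has a unique vacuum and a mass gap.
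\end{abstract}

\maketitle

\section{Introduction}

\noindent
On a finite lattice, the gauge theory of Kogut and Susskind \cite{KS} is an ordinary quantum mechanical system. Its Hamiltonian consists of an electric term, which is a Laplacian, and a magnetic term, which couples neighbouring edges. The central problem is to remove the cutoffs and to show that the resulting theory has a mass gap and confines electric flux. At fixed lattice spacing, the dynamics in infinite volume was constructed by Grundling and Rudolph \cite{GR}. Arici, Stienstra and van Suijlekom \cite{ASvS} arranged the Hilbert spaces and observable algebras of all lattices in direct systems, and showed that the electric term is compatible with these systems. They asked whether an interacting time evolution exists in the continuum limit. Scaling limits in one space dimension, where there is no magnetic field, were studied in \cite{BS}.

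In two space dimensions, the vacuum is expected to resemble, at long distances, the weight of two-dimensional Euclidean Yang--Mills theory \cite{Gre,Fey,KKN}. There are local Hamiltonians for which this weight is the exact ground state. They were considered on the lattice by Guo, Zheng and Liu \cite{GZL}, and formally in the continuum by Ho\v{r}ava \cite{Hor}. Their magnetic energy density is $|D_AB|^2$ in place of $|B|^2$. The linearized theory is gapless, so a mass gap can only come from the non-abelian interaction.

In this paper we remove both cutoffs from this theory. We prove that the lattice time evolutions converge on the direct limit Hilbert space, and we describe the limit Hamiltonian without reference to a lattice (Theorem \ref{thm:limit}). In particular, rotation invariance is restored. For this Hamiltonian the question of \cite{ASvS} therefore has a positive answer. We then prove that the limit theory confines, with a string tension that is bounded above and below, and that it has a mass gap (Theorem \ref{thm:confinement}). We do not know of an earlier proof of confinement for a non-abelian gauge theory in two space dimensions with both cutoffs removed. We stress that the theory is not Lorentz invariant. The corresponding problem for the magnetic term $|B|^2$ is not solved here.

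In imaginary time our Hamiltonian generates the Langevin dynamics of the two-dimensional Yang--Mills measure, and the closest rigorous results are stated in that language. On the torus, this dynamics was constructed by Chandra, Chevyrev, Hairer and Shen \cite{CCHS}, and Chevyrev and Shen \cite{CS} proved that it is the limit of the lattice dynamics. Both papers use regularity structures. We work in infinite volume and use no stochastic partial differential equations. Instead we show that the energy is almost monotone under refinement of the lattice. At fixed lattice coupling, volume-independent gaps were obtained in \cite{SZZ} for strong coupling, and by Piazza and Shen \cite{PS} for every coupling in two dimensions. For the relativistic action in three space-time dimensions, confinement at fixed lattice spacing and all couplings is known when the centre of the structure group contains a circle \cite{GM,Tom}.

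The order of the exposition is the following. Section \ref{sec:system} introduces the lattice Hamiltonians and their vacuum. Section \ref{sec:refinements} compares the energies on two lattices of which one refines the other. Section \ref{sec:limit} contains the construction of the limit. In Section \ref{sec:confinement} we prove confinement and the mass gap, and we close with some open questions.

\section{The classical and quantum system}
\label{sec:system}

\noindent
Throughout, $G$ is a compact connected semisimple Lie group. Its Lie algebra $\fg$ carries minus the Killing form, so that $-\sum_a \ad(X_a)^2=1$ for an orthonormal basis $(X_a)$. We write $|a|$ for the distance from $a\in G$ to the identity. Constants $C,c>0$ may change from line to line, and depend only on $G$ unless we say otherwise.

\subsection{The classical system}

Space is either the plane $M=\IR^2$ or a cylinder $M=(\IR/L\IZ)\times\IR$ with an integer $L\geq3$. For a connection $A$ with curvature $B$ and conjugate electric field $E$, the classical Hamiltonian is
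\begin{equation}
\label{eq:classical}
\int_M \Bigl( |E|^2+\tfrac14|D_AB|^2 \Bigr).
\end{equation}
Coupling constants in front of the two terms, and Planck's constant, can be absorbed in the units of length and energy after quantization.

Let $M_r$ be the square $[-r,r]^2$ in the plane, or the band $(\IR/L\IZ)\times[-r,r]$ in the cylinder. For $n\geq1$ we put
\[
\eps=\eps_n=2^{-n},\qquad t=\eps^2,
\]
and we let $\Lambda_{n,r}$ be the part of the square lattice of spacing $\eps$ that lies in $M_r$. The configuration space $\cK_{n,r}$ consists of one element $U_e\in G$ for each edge $e$, and reversing $e$ inverts $U_e$. A gauge transformation sends $U_e$ to $g_xU_eg_y^{-1}$, where $e$ runs from $x$ to $y$.

The holonomy $U(c)$ of a path $c$ is the ordered product of its links. We write $U_p$ for the counterclockwise holonomy around a plaquette $p$. The parallel transport of $X\in\fg$ along $c$ is $\Ad(U(c)^{-1})X$. The gradient $\nabla_ef\in\fg$ of a function $f$ is defined by
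\[
\inp{X}{\nabla_ef}=\frac{\d}{\d s}\Big|_{s=0}f(\dots,e^{sX}U_e,\dots).
\]
Its norm does not depend on the orientation of $e$.

\subsection{The quantum system}

Let $p_t$ be the kernel of $e^{t\Delta/2}$ on $G$ with respect to normalized Haar measure. It is a positive class function. We use three standard facts, for $0<t\leq1$.
\begin{enumerate}[(H1)]
\item We have $\int_{|a|>\rho}p_t\leq Ce^{-c\rho^2/t}$ and $|\nabla\log p_t(a)|\leq C(|a|/t+t^{-1/2})$ \cite[Chapter 5]{Hsu}. Hence $\int|a|^2p_t\leq Ct$ and $\int|\nabla\log p_t|^2p_t\leq C/t$.
\item On a fixed neighbourhood of $0\in\fg$, the first and second derivatives of $X\mapsto\log p_t(e^X)+|X|^2/2t$ are bounded uniformly in $t$ \cite{Lud}.
\item The variance of a smooth function $\phi$ under $p_t$ is at most $t\int|\nabla\phi|^2p_t$, because the Ricci curvature of $G$ is non-negative \cite[Section 4.7]{BGL}.
\end{enumerate}

\begin{defi}
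For $i=(n,r)$, put $S_i=-\sum_p\log p_t(U_p)$ and $\Omega_i=e^{-S_i/2}$. The \emph{Hamiltonian} is the operator
\begin{equation}
\label{eq:hamiltonian}
H_i=-\sum_e\Delta_e+\sum_e\Bigl(\tfrac14|\nabla_eS_i|^2-\tfrac12\Delta_eS_i\Bigr)
\end{equation}
on the gauge invariant vectors in $L^2(\cK_i)$.
\end{defi}

\noindent
The first sum is the electric term of \cite{KS}, with the scaling that belongs to two space dimensions. Each term of the second sum involves only the plaquettes that contain $e$. By (H2), $\nabla_eS_i$ is to leading order $\eps$ times a covariant derivative of $B$. Thus \eqref{eq:hamiltonian} discretizes \eqref{eq:classical}, with $-\frac12\Delta_eS_i$ as a counterterm.

The potential in \eqref{eq:hamiltonian} equals $\sum_e\Delta_e\Omega_i/\Omega_i$, so $\Omega_i$ is the ground state and has energy zero. The measure $\mu_i=\Omega_i^2\,\d U$ has mass one, as one sees by integrating out boundary edges one after another. From now on we divide wave functions by $\Omega_i$. Then $H_i$ acts on the space $\cH_i$ of gauge invariant elements of $L^2(\cK_i,\mu_i)$, the vacuum is the function $1$, and the quadratic form of $H_i$ is
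\begin{equation}
\label{eq:form}
\cE_n(f)=\sum_e\int|\nabla_ef|^2\,\d\mu_i .
\end{equation}
Its domain consists of the gauge invariant functions in the Sobolev space $H^1(\cK_i)$. The operator $(1+H_i)^{-1}$ is Markovian, so it does not increase supremum norms. In Sections \ref{sec:refinements} and \ref{sec:limit} it suffices to consider real functions.

\subsection{The vacuum}

The measures $\mu_i$ are marginals of the Yang--Mills measure on $M$ \cite{Dri,Lev}. This is a random multiplicative assignment of holonomies $U(c)$ to all polygonal paths. On a polygonal graph that divides $M_r$ into discs $F$, its law is $\prod_Fp_{|F|}(U(\partial F))\,\d U$. It is invariant under gauge transformations and under isometries of $M$. The holonomy around a simple contractible polygon of area $A$ has law $p_A$. We write $\IE$ for its expectation and $\|\cdot\|$ for its $L^2$-norm.

\begin{lem}
\label{lem:continuity}
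Let $c$ be a segment of length at most $1$, and let $\delta\leq1/100$. Let $c'$ be a polygonal path within distance $\delta$ of $c$, whose end points are within distance $\delta$ of the corresponding end points of $c$. Suppose that all pieces of $c'$ point into one closed coordinate quadrant that contains the direction of $c$. Form a loop $\ell$ from $c$ and $c'$ by joining corresponding end points by segments. Then $\IE|U(\ell)|^2\leq C\delta$.
\end{lem}

\begin{proof}
We may assume that the quadrant is the first one. Take a line parallel to $c$ at distance $2\delta$, and project $c$ and $c'$ onto it in the direction $(1,-1)$. Both projections are injective. Each of the two paths therefore bounds, with its projection and two projecting segments, a simple polygon of area $O(\delta)$. The loop $\ell$ is a product of conjugates of these two polygons and of two quadrilaterals of diameter $O(\delta)$, taken with suitable orientations. Each quadrilateral is a product of two triangles. The claim follows from (H1), since $|\cdot|$ is subadditive and invariant under conjugation.
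\end{proof}

\section{Refinements of the quantum system}
\label{sec:refinements}

\noindent
The graphs $\Lambda_{n,r}$, with integers $n,r\geq1$, form a directed system of refinements in the sense of \cite{ASvS}. We first describe the resulting system of Hilbert spaces. We then estimate the change in energy when the lattice spacing is doubled, and when the volume is reduced.

\subsection{Hilbert spaces}

For $i\leq j$, multiplication of links defines a map $\cK_j\to\cK_i$ that sends $\mu_j$ to $\mu_i$. Pull-back gives isometries $\cH_i\to\cH_j$. These are the maps of \cite{ASvS}, except that the interacting vacuum has taken the place of Haar measure. The value of \eqref{eq:form} does not change when $r$ is increased, which is why $r$ is absent from the notation.

A \emph{polygonal observable} is a function $\phi(U(c_1),\dots,U(c_k))$, where the $c_j$ are oriented segments of length at most $1$, and $\phi$ is smooth and invariant under gauge transformations at their end points. Let $\cH$ be the closure of the space of polygonal observables in $L^2$. The isometries of $M$ act unitarily on $\cH$. We write $f^\tau$ for the translate of $f$ by $\tau\in M$.

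If the segments $c_j$ are replaced by paths $c_j'$ as in Lemma \ref{lem:continuity}, and common end points remain common, then $\phi$ changes by $O(\sqrt\delta)$ in $L^2$. To see this, apply the gauge transformation given by the holonomies of the joining segments. Two consequences follow. Translations act strongly continuously on $\cH$. Also, since segments can be approximated by lattice staircases,
\[
\cH=\overline{\bigcup\nolimits_i\cH_i}=\varinjlim\cH_i .
\]
We denote the orthogonal projection onto $\cH_i$ by $P_i$. It is the conditional expectation given the links of $\Lambda_i$, and it does not increase supremum norms.

\subsection{Subdivision of the lattice}

A non-constant function on a coarse lattice has a much larger energy on a fine one, so the Hamiltonians are not compatible with the inclusions. They are almost compatible with the projections. The proof writes the gradient of a conditional expectation as a mean gradient plus a covariance, as in the two-scale method of \cite{GOVW}.

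\begin{prop}
\label{prop:subdivision}
There is an $n_0$, depending only on $G$, such that for all $n>n_0$ and all bounded $f\in\cH_{n,r}$ of finite energy,
\[
\cE_{n-1}(P_{n-1,r}f)^{1/2}\leq(1+C\eps_n^{1/2})\,\cE_n(f)^{1/2}+C\eps_n|M_r|^{1/2}\|f\|_\infty .
\]
\end{prop}

\begin{proof}
We may assume that $f$ is smooth, by applying the heat semigroup of $\cK_{n,r}$. We call the plaquettes of $\Lambda_{n-1,r}$ \emph{cells}. Each cell $Q$ has four fine plaquettes and four interior fine edges. Let $\Sigma$ denote the links on the remaining fine edges. Given $\Sigma$, the interiors of different cells are independent, with densities proportional to $\prod_{p\subset Q}p_t(U_p)$. The function $g=\IE[f\mid\Sigma]$ is gauge invariant, so it depends only on the coarse links. Hence $g=P_{n-1,r}f$.

\emph{Step 1: lifting a coarse derivative.} Fix a coarse edge $\hat e$ and a unit vector $X\in\fg$. Put $w_{\hat e,e}=\frac12$ for the two halves $e$ of $\hat e$. Put $w_{\hat e,e}=\frac14$ for the edges $e$ that are parallel to $\hat e$ and interior to a cell adjacent to $\hat e$. All other weights are zero, and parallel edges are oriented alike. Then
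\begin{equation}
\label{eq:weights}
\sum_ew_{\hat e,e}\leq2,\qquad\sum_{\hat e}w_{\hat e,e}\leq\tfrac12 .
\end{equation}
Let $X_e$ be the transport of $X$ from the source of $\hat e$ to the source of $e$, first along $\hat e$ and then perpendicularly to it. Define the vector field
\[
Y=\sum_ew_{\hat e,e}\inp{X_e}{\nabla_e}.
\]
The part of $Y$ that acts on $\Sigma$ sends $g$ to $\inp{X}{\nabla_{\hat e}g}$. The part that acts on the interior links has zero divergence for Haar measure, since $X_e$ does not depend on $U_e$. Differentiating the conditional expectation therefore gives
\begin{equation}
\label{eq:lift}
\inp{X}{\nabla_{\hat e}g}=\IE[Yf\mid\Sigma]+\sum_{Q\supset\hat e}\Cov(f,s_Q\mid\Sigma),
\qquad s_Q=Y\sum_{p\subset Q}\log p_t(U_p).
\end{equation}
Sum the squares of the first term on the right over $X=X_a$ and over $\hat e$, and take the expectation. By \eqref{eq:weights} and the Cauchy--Schwarz inequality, the result is at most $\cE_n(f)$. It remains to estimate the covariances. In each of them we may replace $f$ by $f_Q$, its conditional expectation given $\Sigma$ and the interior of $Q$.

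\emph{Step 2: the variance of $s_Q$.} Put $\rho=t^{2/5}$, and let $A$ be the event that $|U_p|\leq\rho$ for all four plaquettes of $Q$. Call $\Sigma$ \emph{good} if $\IP(A^c\mid\Sigma)\leq t^{10}$. By (H1) and Markov's inequality, $\Sigma$ is good except with probability $Ct^{10}$. For good $\Sigma$ we have $|U(\partial Q)|\leq4\rho$.

On $A$ there is a gauge in which all twelve links of $Q$ are within $C\rho$ of the identity. We transform $X$ along with the links. In this gauge $Y\log U_p=\pm X/4+O(\rho)$, with the same sign for all four plaquettes, and $\sum_p\log U_p=\log U(\partial Q)+O(\rho^2)$. By (H2),
\[
s_Q=\mp\frac1{4t}\inp{X}{\log U(\partial Q)}+O(\rho^2/t)\qquad\text{on }A .
\]
Here $\partial Q$ is based at the source of $\hat e$, so the main term is gauge invariant and depends only on $\Sigma$ and $X$. Moreover $|s_Q|\leq C/t$ everywhere, by (H1). Hence
\begin{equation}
\label{eq:score}
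\Var(s_Q\mid\Sigma)\leq Ct^{-2/5}\qquad\text{for good }\Sigma .
\end{equation}

\emph{Step 3: the variance of $f_Q$.} Fix a good $\Sigma$. By gauge invariance, we may set seven of the eight boundary links of $Q$ and one of its interior links equal to $1$. Write the other interior links, in cyclic order, as $e^{x_1},e^{x_2},e^{x_3}$. On $A$ we have $|x|\leq C\rho$.

When $U(\partial Q)=1$, the four logarithms $\log U_p$ are to first order, and up to signs, $x_1$, $x_2-x_1$, $x_3-x_2$ and $x_3$. So $\sum_p|\log U_p|^2$ has a positive definite Hessian at $x=0$. By continuity and (H2), there is a fixed ball $D$ around $0\in\fg^3$ with the following property for small $t$: the conditional density of $x$ on $D$ is $e^{-V}$, where $\operatorname{Hess}V\geq c/t$. The Brascamp--Lieb inequality \cite{BL} then gives a Poincar\'e inequality with constant $Ct$ for the law of $x$ conditioned on $D$.

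The complement of $D$ has conditional probability at most $t^{10}$. For an interior edge $e$ of $Q$, the gradient $\nabla_ef_Q$ is the conditional expectation of $\nabla_ef$. We conclude that
\begin{equation}
\label{eq:local}
\Var(f_Q\mid\Sigma)\leq Ct\sum_{e\text{ interior to }Q}\IE\bigl[|\nabla_ef|^2\bigm|\Sigma\bigr]+4t^{10}\|f\|_\infty^2 .
\end{equation}

\emph{Step 4: summation.} For good $\Sigma$ we combine \eqref{eq:score} and \eqref{eq:local}. For other $\Sigma$ the covariance is at most $C\|f\|_\infty/t$. Therefore
\[
\|\Cov(f,s_Q\mid\Sigma)\|^2\leq Ct^{3/5}\sum_{e\text{ interior to }Q}\|\nabla_ef\|^2+Ct^8\|f\|_\infty^2 .
\]
There are $|M_r|/4t$ cells, each with four sides. The triangle inequality, applied to \eqref{eq:lift}, now gives the claim.
\end{proof}

\subsection{Reduction of the volume}

The error in Proposition \ref{prop:subdivision} grows with the volume, so we need a way of localizing wave functions. Conditioning on a fixed region can create a large energy at its boundary. We avoid this by averaging over the position of the boundary.

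\begin{prop}
\label{prop:volume}
Let $f\in\cH_{n,r}$ be bounded and of finite energy, and let $R\geq1$ be an integer. There is a function $A_Rf\in\cH_{n,2R}$ with $\|A_Rf\|_\infty\leq\|f\|_\infty$ and $P_{n,R}A_Rf=P_{n,R}f$, such that
\[
\cE_n(A_Rf)^{1/2}\leq\cE_n(f)^{1/2}+C\|f\|/R .
\]
\end{prop}

\begin{proof}
For $s\in\eps\mathbb N$, let $\IE_s$ be the conditional expectation given the links of $\Lambda_{n,s}$. Put $f_s=\IE_sf$ and
\[
A_Rf=\frac\eps R\sum_{R\leq s<2R}f_s .
\]
Only the energy bound needs proof. We may assume that $f$ is smooth and that $r\geq2R$. The conditional density of the links outside $M_s$ is the product of $p_t(U_p)$ over the plaquettes outside $M_s$. For an edge $e$ in $M_s$ this gives
\[
\nabla_ef_s=\IE_s[\nabla_ef]+1_{\{e\subset\partial M_s\}}\,\IE_s[f\sigma_e],
\qquad\sigma_e=\nabla_e\log p_t(U_{p(e)}),
\]
where $p(e)$ is the plaquette outside $M_s$ that contains $e$. The first term contributes at most $\|\nabla_ef\|$ to $\|\nabla_eA_Rf\|$.

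Each $p(e)$ has its own edge on $\partial M_{s+\eps}$. Given the links in $M_s$ and on the edges that leave $M_s$, the holonomies $U_{p(e)}$ are therefore independent with law $p_t$. So the $\sigma_e$ are conditionally centred and uncorrelated, with variance at most $C/t$. They depend only on links in $M_{s+\eps}$, so $\IE_s[f\sigma_e]=\IE_s[(f_{s+\eps}-f_s)\sigma_e]$. By Bessel's inequality,
\[
\sum_{e\subset\partial M_s}\|\IE_s[f\sigma_e]\|^2\leq\frac C{\eps^2}\|f_{s+\eps}-f_s\|^2 .
\]
Different values of $s$ give disjoint sets of edges, and the increments $f_{s+\eps}-f_s$ are orthogonal. After multiplication by $(\eps/R)^2$, the boundary terms thus sum to at most $C\|f\|^2/R^2$.
\end{proof}

\section{The continuum limit}
\label{sec:limit}

\noindent
We now define a Hamiltonian on $\cH$ without using a lattice, and prove that it is the limit of the $H_i$.

\subsection{Smeared observables}

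Let $\cS$ be the space of finite sums of expressions
\begin{equation}
\label{eq:smeared}
f=\int_M\rho(\tau)\,\phi^\tau\,\d\tau ,
\end{equation}
where $\phi$ is a polygonal observable and $\rho\in C_c(M)$. These expressions represent a dense subspace of $\cH$. For a point $y$ on one of the segments $c_j$ of $\phi$, let $\nabla_{j,y}\phi$ be the transport of $\nabla_j\phi$ along $c_j$ to $y$. The functional derivative of \eqref{eq:smeared} with respect to $A_\alpha(z)$, for $\alpha=1,2$, is
\begin{equation}
\label{eq:derivative}
D_\alpha f(z)=\sum_j\int_{c_j}\rho(z-y)\,(\nabla_{j,y}\phi)^{z-y}\,\d y_\alpha .
\end{equation}
The integrand is a bounded, gauge covariant vector at the point $z$. By Lemma \ref{lem:continuity}, it is continuous in $y$ with values in $L^2$. We extend $D_\alpha$ linearly to $\cS$. By translation invariance of the measure and continuity of $\rho$, the function $z\mapsto\IE|D_\alpha f(z)|^2$ is continuous. It has compact support.

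\begin{defi}
For $f\in\cS$ we put
\[
\cE^0(f)=\int_M\IE\bigl(|D_1f(z)|^2+|D_2f(z)|^2\bigr)\,\d z .
\]
For $f\in\cH$, we let $\cE(f)$ be the infimum of $\liminf_k\cE^0(f_k)$ over all sequences of expressions $f_k\in\cS$ that converge to $f$ in $\cH$.
\end{defi}

\noindent
The functional $\cE$ is lower semicontinuous by construction, and it inherits homogeneity and the parallelogram law from $\cE^0$. It is therefore a closed quadratic form (cf.\ \cite{Sim}), and in particular it is weakly lower semicontinuous. It is densely defined, because it is finite on $\cS$. We let $H\geq0$ be the associated self-adjoint operator. Since $\cS$ and $\cE^0$ are invariant under the isometries of $M$, these isometries commute with $H$.

\begin{lem}
\label{lem:smearing}
\begin{enumerate}[(1)]
\item For each $f\in\cS$ there are an $r$ and vectors $f_n\in\cH_{n,r}$ with $f_n\to f$ and $\limsup_n\cE_n(f_n)\leq\cE^0(f)$.
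\item There are contractions $T_n$ of $\cH$ that converge strongly to the identity, such that $\cE(T_ng)\leq\cE_n(g)$ for all $r$ and all $g\in\cH_{n,r}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Tile $M$ by the squares of side $\eps$ centred at the lattice vertices. To a segment in general position we assign the staircase that visits the centres of the squares which the segment meets. Define $f_n$ by replacing every $c_j+\tau$ in \eqref{eq:smeared} by its staircase. Then $f_n\to f$ by Lemma \ref{lem:continuity}.

Let $e$ be an edge in the positive direction $\alpha$, and let $e^*$ be the dual edge. The staircase of $c_j+\tau$ uses $e$ exactly when $c_j+\tau$ crosses $e^*$. This means that $\tau=z-y$ with $z\in e^*$ and $y\in c_j$. In these variables $\d\tau=\d z\,|\d y_\alpha|$, and the sign of $\d y_\alpha$ is the sense in which $e$ is traversed. Hence
\[
\nabla_ef_n=\int_{e^*}D^n_\alpha f(z)\,\d z .
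\]
Here $D^n_\alpha f(z)$ is given by \eqref{eq:derivative}, with all segments replaced by staircases and with the gradient transported to the source of $e$.

Apply Lemma \ref{lem:continuity} to the segments, after splitting the differentiated one at $z$. It shows that $D^n_\alpha f(z)$, transported to $z$, differs from $D_\alpha f(z)$ by $O(\sqrt\eps)$ in $L^2$. The constant depends on $f$ but not on $z$. By the Cauchy--Schwarz inequality,
\[
\cE_n(f_n)\leq\sum_{\alpha}\sum_{e\parallel\alpha}\eps\int_{e^*}\IE|D_\alpha f(z)|^2\,\d z+o(1).
\]
The right-hand side is a Riemann sum for $\cE^0(f)$.

(2) Let $\rho_n(\tau)=\eps^{-2}(1-|\tau_1|/\eps)_+(1-|\tau_2|/\eps)_+$ and $T_ng=\int\rho_n(\tau)g^\tau\,\d\tau$. These operators are contractions and converge strongly to the identity. For smooth $g\in\cH_{n,r}$ we have $T_ng\in\cS$. The lattice translates of $\rho_n$ sum to $\eps^{-2}$, so
\[
\sum_{e\parallel\alpha}\int_e\rho_n(z-y)\,\d y_\alpha\leq\eps^{-1}.
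\]
By the Cauchy--Schwarz inequality and translation invariance,
\[
\IE|D_\alpha T_ng(z)|^2\leq\eps^{-1}\sum_{e\parallel\alpha}\|\nabla_eg\|^2\int_e\rho_n(z-y)\,\d y_\alpha .
\]
Integration over $z$ gives $\cE^0(T_ng)\leq\cE_n(g)$. The general case follows by lower semicontinuity.
\end{proof}

\subsection{The Hamiltonian}

Fix any sequence $i_k=(n_k,r_k)$ with $n_k\to\infty$ and $r_k\to\infty$. The next result is Mosco convergence \cite{Mos}, restricted in its second part to uniformly bounded sequences.

\begin{prop}
\label{prop:mosco}
\begin{enumerate}[(1)]
\item For every $f\in\cH$ there are $f_k\in\cH_{i_k}$ with $f_k\to f$ and $\limsup_k\cE_{n_k}(f_k)\leq\cE(f)$.
\item If $f_k\in\cH_{i_k}$ converges weakly to $f$ and $\sup_k\|f_k\|_\infty<\infty$, then $\cE(f)\leq\liminf_k\cE_{n_k}(f_k)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from Lemma \ref{lem:smearing}(1) by a diagonal argument.

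For (2), let $b=\sup_k\|f_k\|_\infty$. We may assume that $\cE_{n_k}(f_k)$ converges to a finite limit $a^2$, with $a\geq0$. After passing to a subsequence, $A_Rf_k$ converges weakly to some $f^{(R)}$ for every integer $R$.

Fix $R$ and $n\geq n_0$. Apply Proposition \ref{prop:volume} to $f_k$, and then apply Proposition \ref{prop:subdivision} at each of the levels $n_k,n_k-1,\dots,n+1$. The errors form geometric series, so the resulting bound is uniform in $k$. Since $\cE_n$ is weakly lower semicontinuous on $\cH_{n,2R}$, the vector $g_n=P_{n,2R}f^{(R)}$ satisfies
\[
\cE_n(g_n)^{1/2}\leq(1+C\eps_n^{1/2})\bigl(a+Cb/R+C\eps_n|M_{2R}|^{1/2}b\bigr).
\]
The vector $f^{(R)}$ lies in the closure of $\bigcup_n\cH_{n,2R}$. Hence $g_n\to f^{(R)}$, and so $T_ng_n\to f^{(R)}$. Lemma \ref{lem:smearing}(2) gives
\[
\cE(f^{(R)})^{1/2}\leq a+Cb/R .
\]
Finally, $\|f^{(R)}\|\leq b$, and $P_{n,R}f^{(R)}=P_{n,R}f$ for all $n$. So $f^{(R)}$ converges weakly to $f$ as $R\to\infty$, and $\cE(f)\leq a^2$.
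\end{proof}

\begin{thrm}
\label{thm:limit}
Let $M$ be the plane or a cylinder. For every bounded continuous function $F$ on $[0,\infty)$,
\[
F(H_{n,r})P_{n,r}\longrightarrow F(H)\qquad\text{strongly on }\cH
\]
as $n$ and $r$ tend to infinity, at arbitrary relative rates. In particular, $e^{isH_{n,r}}P_{n,r}\to e^{isH}$ for all $s\in\IR$. The limit Hamiltonian $H$ is self-adjoint and non-negative, annihilates the vacuum $1$, and commutes with all isometries of $M$.
\end{thrm}

\begin{proof}
Only the convergence remains to be proved. Let $\phi\in\cH$ be real and bounded, and put $u_k=(1+H_{i_k})^{-1}P_{i_k}\phi$. Then $\|u_k\|_\infty\leq\|\phi\|_\infty$, and $u_k$ minimizes
\[
J_k(u)=\cE_{n_k}(u)+\|u\|^2-2\inp{\phi}{u}
\]
over $\cH_{i_k}$. Let $J$ be the corresponding functional for $\cE$ on $\cH$. If a subsequence of $(u_k)$ converges weakly to $u$, then Proposition \ref{prop:mosco} gives, along that subsequence,
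\[
J(u)\leq\liminf J_k(u_k)\leq\limsup J_k(u_k)\leq\min J .
\]
Thus $u=(1+H)^{-1}\phi$ and $J_k(u_k)\to J(u)$. The energy and the norm are separately lower semicontinuous along the subsequence, so $\|u_k\|\to\|u\|$. Hence the whole sequence converges in norm.

Bounded functions are dense in $\cH$, so $(1+H_{i_k})^{-1}P_{i_k}\to(1+H)^{-1}$ strongly. The Stone--Weierstrass theorem gives the claim for $F\in C_0([0,\infty))$. For general $F$, apply this to $F_0$ and $FF_0$ with $F_0\in C_0([0,\infty))$, and use that the vectors $F_0(H)\psi$ are dense in $\cH$.
\end{proof}

\noindent
The reduced observable algebra of \cite{ASvS} is the direct limit of the algebras of compact operators $B_0(\cH_i)$, which is $B_0(\cH)$. It now carries an interacting dynamics.

\begin{cor}
For $T\in B_0(\cH)$ and $s\in\IR$, the operators $e^{isH_i}P_iTP_ie^{-isH_i}$ converge in norm to $e^{isH}Te^{-isH}$. For bounded functions $f_1,\dots,f_k\in\cH$, acting by multiplication, the real-time vacuum correlation functions of $P_if_1,\dots,P_if_k$ converge to those of $f_1,\dots,f_k$.
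\end{cor}

\begin{proof}
It suffices to prove the first statement for operators of rank one, and for these it follows from Theorem \ref{thm:limit}. For the second, multiplication by $P_if_j$ converges strongly to multiplication by $f_j$. Products of bounded, strongly convergent families converge strongly.
\end{proof}

\begin{rem}
Semisimplicity has not been used so far. Theorem \ref{thm:limit} holds for every compact connected Lie group with an invariant inner product.
\end{rem}

\section{Confinement in the continuum limit}
\label{sec:confinement}

\noindent
On the cylinder, an element $z$ of the centre of $G$ acts on $\cH_i$ by multiplying all horizontal links in one column of plaquettes by $z$. By gauge invariance, the choice of column is immaterial. These unitaries $Z_z$ are compatible with refinements and commute with the $H_i$. They therefore extend to $\cH$ and commute with $H$. Following 't~Hooft \cite{tH}, the states with \emph{electric flux} $\chi$, where $\chi$ is a character of the centre, form the space
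\[
\cH^\chi=\{f\in\cH: Z_zf=\chi(z)f\text{ for all }z\}.
\]
The theory confines if the lowest energy in $\cH^\chi$ grows linearly in $L$ for $\chi\neq1$. We prove this by showing that each vertical strip crossed by the flux carries a fixed amount of energy. That decorrelation and centre symmetry together lead to confinement is a familiar principle, see \cite{Cha}.

\subsection{The energy in a strip}

Fix $n$, and consider the infinite lattice of spacing $\eps_n$ in $M$. Under the Yang--Mills measure, the vertical links are independent and Haar distributed. Given them, the columns of horizontal links are independent. Each column is a stationary Markov chain whose transition laws are translates of $p_t$.

Let $S$ be a vertical strip of width at least $2$, bounded by two lattice lines. Its \emph{edges} are the edges in $S$ that do not lie on these two lines. Let $\cO$ be the $\sigma$-algebra generated by all other links of the lattice. Put
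\[
\theta=\tfrac12\bigl(1+e^{-1/4}\bigr),\qquad\gamma=\tfrac1{50}\bigl(1-\sqrt\theta\bigr)^2>6\cdot10^{-5}.
\]

\begin{prop}
\label{prop:strip}
Let $f$ be a smooth function of finitely many links, invariant under gauge transformations at the vertices in the interior of $S$. Then
\[
\gamma\,\bigl\|f-\IE[f\mid\cO]\bigr\|^2\leq\sum_{e\text{ edge of }S}\|\nabla_ef\|^2 .
\]
\end{prop}

\noindent
The proof uses a martingale decomposition, as in \cite{LY}, and flux insertions along dual paths, which are the ribbon operators of \cite{Kit}. Averaging over several paths makes their parallel transports cancel. This plays the role that positive Ricci curvature has in the path space inequalities of \cite{GW}.

\begin{proof}
We may assume that $f$ is real. We measure positions in lattice units, and put $N=1/\eps\geq2$.

\emph{Step 1: the martingale.} Let $\cF_y$ be generated by $\cO$ and the links of $S$ at heights up to $y$, and put $f_y=\IE[f\mid\cF_y]$. For large $y$ we have $f_y=f$. As $y\to-\infty$ we have $f_y\to\IE[f\mid\cO]$, because $p_s\to1$ uniformly as $s\to\infty$.

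Condition on $\cF_{y-1}$ and on the vertical links between heights $y-1$ and $y$. The horizontal links of $S$ at height $y$ are then independent, and their laws are translates of $p_t$. By gauge invariance at the interior vertices of height $y$, the conditional mean of $f_y$ does not depend on the new vertical links of $S$. So it equals $f_{y-1}$. By (H3) and the orthogonality of martingale increments,
\begin{equation}
\label{eq:martingale}
\bigl\|f-\IE[f\mid\cO]\bigr\|^2\leq N^{-2}\sum_{e_0}\|\nabla_{e_0}f_{y(e_0)}\|^2 ,
\end{equation}
where $e_0$ runs over the horizontal edges of $S$ and $y(e_0)$ is the height of $e_0$.

\emph{Step 2: moving a derivative along a dual path.} Fix $e_0$ at height $y$, and a unit vector $X\in\fg$. Choose a height $y^*>y$ above all links on which $f$ depends. Consider a self-avoiding dual path in $S$ that crosses $e_0$ upwards, stays above height $y$, and ends when it first crosses height $y^*$. Let $e_0,\dots,e_K$ be the edges that it crosses, oriented from its left to its right. The left side of the path joins their sources and uses none of these edges. Let $X_j$ be the transport of $X$ along the left side to the source of $e_j$.

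The substitution $U_{e_j}\mapsto e^{sX_j}U_{e_j}$, for $0\leq j\leq K$, conjugates the holonomy of each plaquette on the path. It leaves the other plaquettes between heights $y$ and $y^*$ unchanged. It also preserves Haar measure, since the $X_j$ do not depend on the crossed links. So it maps the conditional law given $\cF_y$ to the conditional law in which $U_{e_0}$ is replaced by $e^{sX}U_{e_0}$. Hence
\begin{equation}
\label{eq:path}
\inp{X}{\nabla_{e_0}f_y}=\IE\Bigl[\sum_j\inp{X_j}{\nabla_{e_j}f}\Bigm|\cF_y\Bigr].
\end{equation}

\emph{Step 3: averaging over paths.} Let $e_0$ have left end point $(x,y)$. We assume that its column lies in the left half of $S$, or is the middle column. For the other columns we use the mirror image of the construction.

Put $y_k=y+2Nk$. On entering row $y_k$, the path tosses a fair coin. On heads it goes straight up. On tails it goes $N$ steps to the right, $N$ steps up and $N$ steps to the left, and then continues upwards. It stays in $S$, whose width is at least $2N$. Let $\Pi_k(e_0)$ be the set of edges that it can cross from height $y_k$ up to, but not including, its crossing of height $y_{k+1}$. This set has $5N$ elements.

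Let $X^{(k)}$ be the transport of $X$ to the vertex $(x,y_k)$, averaged over the first $k$ tosses. It is $\cF_{y_k}$-measurable. The two possible left sides between $y_k$ and $y_{k+1}$ differ by the boundary of the rectangle $[x,x+N]\times[y_k+1,y_k+N]$. Its area in $M$ is $A=1-1/N\geq\frac12$. Given $\cF_{y_k+1}$, its holonomy $h$ has law $p_A$, so the conditional mean of $\Ad(h)$ is the scalar $e^{-A/2}$. This is where semisimplicity enters. We have $|X^{(k+1)}|=\frac12|v+\Ad(h)v|$, where $v$ is the transport of $X^{(k)}$ to $(x,y_k+1)$ and $h$ is suitably oriented. By induction,
\[
\IE\bigl[|X^{(k)}|^2\bigm|\cF_y\bigr]\leq\theta^k .
\]

Now average \eqref{eq:path} over the tosses. For $e\in\Pi_k(e_0)$, the coefficient of $\nabla_ef$ has norm at most $|X^{(k)}|$. The conditional Cauchy--Schwarz inequality, followed by a supremum over $X$, gives
\[
|\nabla_{e_0}f_y|\leq\sum_{k\geq0}\theta^{k/2}\sum_{e\in\Pi_k(e_0)}\IE\bigl[|\nabla_ef|^2\bigm|\cF_y\bigr]^{1/2}.
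\]
It follows that
\[
\|\nabla_{e_0}f_y\|^2\leq\frac{5N}{1-\sqrt\theta}\sum_{k\geq0}\theta^{k/2}\sum_{e\in\Pi_k(e_0)}\|\nabla_ef\|^2 .
\]
For fixed $k$, the sets $\Pi_k(e_0)$ are translates of two mirror patterns. So a given edge $e$ lies in at most $10N$ of them. Summing over $e_0$ and inserting the result in \eqref{eq:martingale} completes the proof.
\end{proof}

\subsection{The energy of a flux}

\begin{thrm}
\label{thm:confinement}
Let $H$ be the Hamiltonian of Theorem \ref{thm:limit}.
\begin{enumerate}[(1)]
\item Let $M$ be the cylinder of circumference $L$, and let $\chi$ be a non-trivial character of the centre of $G$. Let $\pi$ be an irreducible representation on which the centre acts by $\chi$, with Casimir $c_\pi$. Then
\[
\tfrac13\gamma\,L\;\leq\;\inf\operatorname{spec}\bigl(H|_{\cH^\chi}\bigr)\;\leq\;2c_\pi e^{3c_\pi/2}\,L .
\]
\item Let $M$ be the plane. Then the kernel of $H$ is spanned by the vacuum, and $H$ has no spectrum in $(0,\gamma)$.
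\end{enumerate}
\end{thrm}

\begin{proof}
We begin with the lower bounds. Let $f\in\cH_{n,r}\cap\cH^\chi$ be smooth. The cylinder contains $\lfloor L/2\rfloor\geq L/3$ strips of width $2$ with disjoint sets of edges. For each of them, $Z_z$ can be implemented in a column of the strip. It then preserves the measure and fixes the links that generate $\cO$. Hence $\IE[f\mid\cO]=\chi(z)\IE[f\mid\cO]$, and this conditional expectation vanishes. Summing Proposition \ref{prop:strip} over the strips gives $\cE_n(f)\geq\frac13\gamma L\|f\|^2$.

On the plane, choose a strip that contains $M_r$ in its interior. The links in $M_r$ are independent of $\cO$. So $\cE_n(f)\geq\gamma\|f-\IE f\|^2$ for smooth $f\in\cH_{n,r}$.

These two inequalities bound the norm of $(1+H_i)^{-1}P_i$ on $\cH^\chi$ and on $1^\perp$, respectively. Such bounds are preserved by strong limits. Theorem \ref{thm:limit} therefore gives (2) and the lower bound in (1).

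For the upper bound we construct a trial state. Choose independent uniform variables $x_k\in[k,k+1)$ and $y_k\in[0,1)$, for $k\in\IZ/L\IZ$, and round them down to multiples of $\eps$. Let $c$ be the loop around the cylinder that runs at height $y_k$ from $x_k$ to $x_{k+1}$ and then moves vertically to height $y_{k+1}$. Put $W_c=\tr\pi(U(c))$, and let $f_n\in\cH_{n,1}\cap\cH^\chi$ be the average of $W_c$ over this random choice.

We compute in the gauge in which all vertical links equal $1$. The columns are then independent. If $a,a'$ are the links at heights $y,y'$ in one column, then for every matrix $T$,
\[
\IE\bigl[\pi(a)T\pi(a')^*\bigr]=e^{-c_\pi\eps|y-y'|/2}\,\frac{\tr T}{\dim\pi}\,1 .
\]
We multiply these maps around the cylinder. Let $A(c,c')$ be the area between two of the loops, and recall that $\sum_a\pi(X_a)\pi(X_a)^*=c_\pi$. We obtain
\begin{equation}
\label{eq:overlap}
\inp{W_c}{W_{c'}}=e^{-c_\pi A(c,c')/2},\qquad
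\bigl|\IE\inp{\nabla_eW_c}{\nabla_eW_{c'}}\bigr|=c_\pi\,1_{\{e\subset c\cap c'\}}\,e^{-c_\pi A(c,c')/2}.
\end{equation}
The first formula also applies to loops from two different lattices, by passing to the finer one. It shows that $(f_n)$ converges in norm to a non-zero vector $f\in\cH^\chi$.

Let $\tilde\IP$ be the law of two independent loops $c,c'$, reweighted by $e^{-c_\pi A(c,c')/2}$ and normalized. By \eqref{eq:overlap},
\[
\cE_n(f_n)\leq c_\pi\|f_n\|^2\sum_e\tilde\IP(e\subset c\cap c').
\]
Suppose that the source of $e$ has first coordinate in $[k,k+1)$. The event $e\subset c$ depends only on $x_k$, $y_{k-1}$ and $y_k$, and it has probability at most $\eps$ before reweighting. Changing these three variables in both loops changes $A(c,c')$ by at most $3$. Hence $\tilde\IP(e\subset c\cap c')\leq e^{3c_\pi/2}\eps^2$. At most $2L/\eps^2$ edges can occur, so
\[
\cE_n(f_n)\leq2c_\pi e^{3c_\pi/2}L\,\|f_n\|^2 .
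\]
The $f_n$ are uniformly bounded. Proposition \ref{prop:mosco}(2), applied to their real and imaginary parts, gives the same inequality for $\cE(f)$.
\end{proof}

\begin{rem}
Proposition \ref{prop:strip} also applies to a static quark and antiquark at lattice vertices $x,y$ of the plane, in a representation $\pi$ as above. The matrix entries of their wave function are gauge invariant away from $x$ and $y$. They change by the factor $\chi(z)^{\pm1}$ when a column between $x$ and $y$ is multiplied by $z$. The energy of the pair is therefore at least $\gamma\lfloor|x_1-y_1|/2\rfloor$, uniformly in the lattice spacing and the volume.
\end{rem}

\subsection{Outlook}

\noindent
Our arguments use the explicit vacuum in two ways. Its consistency under refinement gives the direct system, and its Markov property controls the conditional expectations. Neither is available for the Kogut--Susskind Hamiltonian. A natural intermediate problem is to add a multiple of $\int|B|^2$ to \eqref{eq:classical}. The linearized theory then becomes relativistic at long distances, and one would like to know that Theorems \ref{thm:limit} and \ref{thm:confinement} persist.

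Several questions remain for the theory constructed here. We have shown that $\cE$ is the relaxation of $\cE^0$, but not that the two forms agree on $\cS$. We have bounded the flux energy per unit length from both sides, but we have not shown that it converges as $L\to\infty$. Finally, all our results concern zero temperature. The construction of KMS states, which was also raised in \cite{ASvS}, calls for bounds on $\tr e^{-\beta H_i}$ that are uniform in the lattice spacing, and we have not obtained such bounds.

\end{document}
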